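# The compressible Euler limit of the Boltzmann equation at an accommodating wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the compressible Euler limit of the three-dimensional hard-sphere Boltzmann equation in a half-space with Maxwell's boundary condition, for every fixed accommodation coefficient $0<\alpha\le1$. The Euler flow is smooth, and analytic near the wall. It has no symmetry, need not be small, and need not match the velocity or the temperature of the wall. The boundary layer therefore has amplitude of order one, and we show that it obeys the nonlinear compressible Prandtl equations. The result holds for well-prepared data on a time interval independent of the Knudsen number.

## 1. Introduction

Let $\Omega=\mathbb T^2\times(0,\infty)$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and write $x=(\bar x,x_3)$, $v=(\bar v,v_3)$. We study

$$\mathsf TF:=\partial_tF+v\cdot\nabla_xF=\varepsilon^{-1}Q(F,F),\qquad \mathcal BF=0\ \text{ at }x_3=0. \tag{1.1}$$

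Here $Q$ is the symmetrized hard-sphere collision operator. With $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, the boundary operator is

$$\mathcal BF(v)=F(v)-(1-\alpha)F(\bar v,-v_3)-\alpha\mu(v)\,j(F)\quad(v_3>0),\qquad j(F)=\sqrt{2\pi}\int_{v_3<0}|v_3|F\,dv .$$

We write fluid states as $U=(V,u_3,p)$, with $V=(u_1,u_2,\theta)$ and $\rho=p/\theta$. The associated Maxwellian is $M_U=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$. The wall value of $V$ is $V_w=(0,0,1)$.

### Previous results

Without boundary, the compressible Euler limit is due to Nishida [19] and Caflisch [1]; see also [9]. With a wall, it has been proved in three cases:

- for $\alpha=0$, by Guo, Huang and Wang [8];
- for $\alpha=O(\sqrt\varepsilon)$, by Jiang, Luo and Tang [11];
- for $\alpha=1$, by the same authors [12], under a matching assumption on the wall velocity and temperature that removes the leading-order layer.

In all three cases the boundary layers are weak and linear.

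For fixed $\alpha\in(0,1]$, Jiang and Wu [14] proved the linear acoustic limit. They singled out the compressible Euler limit as an open problem, because its leading layer solves the nonlinear compressible Prandtl system.

Strong layers have been treated in the incompressible scaling, where the Mach number tends to zero. Jang and Kim [10] did so for analytic data. Kim and Nguyen [15] and Jiang, Wang, Wu and Zhang [13] did so around shear flows. For the Navier–Stokes equations, the analytic inviscid limit is due to Sammartino and Caflisch [20] in the incompressible case, and to Wang, Wang and Zhang [22] in the two-dimensional isentropic case. Kukavica, Vicol and Wang [16] treat incompressible data that are analytic only near the wall.

To our knowledge, the problem raised in [14] has remained open.

### The result

Let $U^E\in C_b^\infty([-T_0,T_0]\times\overline\Omega)$, with $\inf p^E>0$, solve the Euler equations

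$$\rho D_tu+\nabla p=0,\qquad \tfrac52\rho D_t\theta-D_tp=0,\qquad 3D_tp+5p\operatorname{div}u=0,\qquad u_3|_{x_3=0}=0, \tag{1.2}$$

where $D_t=\partial_t+u\cdot\nabla$. We assume:

- **(H1)** $U^E$ is real analytic, up to the wall, in a neighbourhood of $\{t=0,\ x_3=0\}$.
- **(H2)** The wall temperature $1$ and all values of $\theta^E$ lie in an interval $[\theta_1,\theta_2]$ with $\theta_2<2\theta_1$.

Hypothesis (H2) is the usual temperature condition of the $L^2$–$L^\infty$ method [8, 9]. By the Cauchy–Kovalevskaya theorem, (H1) holds for instance for all analytic periodic data that are symmetric under reflection in the wall.

Fix $\frac1{4\theta_1}<\beta<\frac1{2\theta_2}$. Let $B$ and $B_1$ be the spaces with norms

$$|f|_B=\|e^{\beta|v|^2}f\|_{L^\infty_v},\qquad |f|_{B_1}=|\langle v\rangle^{-1}f|_B.$$

By a solution we mean a mild solution that is bounded with values in $B$.

**Theorem.** *Let $0<\alpha\le1$ and assume (H1) and (H2). There are $T,C,c_1,d>0$ such that, for all small $\varepsilon$, problem (1.1) has a solution $F_\varepsilon\ge0$ on $[0,T]$ with the following properties.*

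**(i) Euler limit.** *On $[0,T]\times\Omega$,*

$$|F_\varepsilon-M_{U^E}|_B\le C\sqrt\varepsilon\Big(1+\frac1{x_3+\sqrt\varepsilon}\Big).$$

**(ii) Prandtl layer.** *Let $V^\infty$ and $P$ be the wall traces of $V^E$ and $p^E$. Every sequence $\varepsilon\to0$ has a subsequence along which*

$$\sup_{t,x}\big|F_\varepsilon-M_{U^E+(V^P(t,\bar x,x_3/\sqrt\varepsilon)-V^\infty,\,0,\,0)}\big|_B\to0 .$$

*The profile $V^P=(\bar u,\theta)(t,\bar x,z)$ and a normal velocity $W$ solve*

$$\begin{gathered}\partial_t\rho+\nabla_{\bar x}\cdot(\rho\bar u)+\partial_z(\rho W)=0,\qquad \rho\theta=P,\\ \rho D\bar u+\nabla_{\bar x}P=\partial_z(\mathsf m\,\partial_z\bar u),\qquad \tfrac52\rho D\theta-DP=\partial_z(\mathsf k\,\partial_z\theta)+\mathsf m|\partial_z\bar u|^2,\\ (V^P,W)|_{z=0}=(V_w,0),\qquad V^P|_{z=\infty}=V^\infty .\end{gathered}\tag{1.3}$$

*Here $D=\partial_t+\bar u\cdot\nabla_{\bar x}+W\partial_z$, and $\mathsf m(\theta)$, $\mathsf k(\theta)$ are the Chapman–Enskog viscosity and heat conductivity.*

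**(iii) Stability.** *Every datum $F^{in}\ge0$ with*

$$|F^{in}-F_\varepsilon(0)|_B\le\varepsilon^9e^{-c_1(2d-x_3)_+/\sqrt\varepsilon}$$

*gives a solution $F\ge0$ on $[0,T]$ with $|F-F_\varepsilon|_B\le C\varepsilon^6$.*

Part (i) gives the rate $\varepsilon^{1/4}$ in $L^2$ on bounded subsets of $\Omega$. By (ii), this rate is sharp whenever $V^\infty\not\equiv V_w$.

The time $T$ is short and the wall is flat. As in results based on the Hilbert expansion, the data are well prepared: $F_\varepsilon(0)$, including its layer profile, is constructed rather than prescribed. Near the wall, (iii) allows only exponentially small perturbations. In view of the instability of shear layers [6], we do not expect polynomial smallness to suffice in general, but we do not prove this.

### Method

Put $h=\sqrt\varepsilon$. A strong layer allows errors to grow like $e^{Ct/h}$. We accept this growth, and construct an approximate solution whose error near the wall is $e^{-c/h}$. The remainder then needs no regularity.

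Near the wall we use no expansion. We run a single iteration for about $1/h$ steps. Each step solves a heat system forward in time, a steady kinetic problem, and the acoustic equations as an evolution in the distance to the wall. An algebra of superpositions of exponentials makes these three operations compatible without loss of derivatives.

We borrow the $L^2$–$L^\infty$ method from [7, 9], the flux form and finite-rank damping from half-space theory [3, 21], and the interior correctors from [1]. The use of exponentials is in the spirit of Ehrenpreis [4]. Exponential accuracy by iteration on shrinking domains follows an idea of Neishtadt [18].

## 2. Linear kinetic theory

### 2.1. Standard facts

Fix $\beta'\in(\beta,\frac1{2\theta_2})$. Fix a compact box $\mathcal U$ of states on which $p>0$ and $\frac1{4\beta}<\theta<\frac1{2\beta'}$. We require it to contain a neighbourhood of the closure of the values of $U^E$ and of $(V_w,0,p^E)$.

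For $U\in\mathcal U$ write $M=M_U$ and $\mathcal L=-2Q(M,\cdot)=\nu-K$. Let $\langle f,g\rangle=\int fg/M\,dv$, with norm $\|\cdot\|$, and put $\|f\|_\nu=\|\nu^{1/2}f\|$. Let $\mathbf P$ be the orthogonal projection onto $\ker\mathcal L=M\operatorname{span}(1,v,|v|^2)$. Note that $\|\langle v\rangle^jf\|\le C_j|f|_B$ for every $j$.

By conservation of energy, the gain and loss parts $Q^\pm$ are bounded from $B\times B$ to $B_1$. We use the following classical facts [2, 5, 7], which are uniform on $\mathcal U$. The operator $\mathcal L$ is symmetric, $\nu\simeq\langle v\rangle$, and

$$\langle\mathcal Lf,f\rangle\ge c\|(I-\mathbf P)f\|_\nu^2,\qquad |\langle Q(f_1,f_2),f\rangle|\le C\|f_1\|_\nu\|f_2\|_\nu\|(I-\mathbf P)f\|_\nu .$$

After conjugation by $e^{\beta|v|^2}$, the operators $K$ and $Q^+(M,\cdot)$ have kernels $k(v,v')$ that are continuous off the diagonal and locally $O(|v-v'|^{-1})$. They satisfy

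$$\int e^{c|v-v'|^2}|k(v,v')|\,dv'\le C\langle v\rangle^{-1}.$$

This is [7, Lemma 3] in the variable $(v-u)/\sqrt\theta$. That lemma applies because $0<\beta\theta-\frac14<\frac14$, and the shift by $u$ costs only a factor $e^{C|v-v'|}$.

Consequently $K$ is a norm limit on $B$ of operators with continuous, compactly supported kernels. So $K$ is compact, and

$$|Kf|_B\le\eta|f|_B+C_\eta\|f\|_{L^1_v}\qquad\text{for every }\eta>0. \tag{2.1}$$

By the Fredholm alternative, $\mathcal L+\mathbf P:B\to B_1$ is invertible. Its inverse is holomorphic in $U$ on a complex neighbourhood of $\mathcal U$. The same statements hold with $\beta'$ in place of $\beta$.

Finally, if $\mathcal Bf=r$, expanding the square gives

$$\int v_3\frac{f^2}\mu\,dv\le-\alpha(2-\alpha)\int_{v_3<0}|v_3|\frac{(f-j(f)\mu)^2}\mu\,dv+C|r|_B|f|_B. \tag{2.2}$$

We write $\|f\|_\infty=\sup|f|_B$.

**Lemma 1.** *Let $\nu(t,x,v)\ge c\langle v\rangle$, and let $K(t,x)$ satisfy (2.1) uniformly. Let $f$ be a bounded solution of $(\mathsf T+\nu-K)f=S$, $\mathcal Bf=r$, for $x\in\mathbb R^3_+$ and $t_0<t<t_1$. Then*

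$$\|f\|_\infty\le C\Delta+C\sup_{t,x_0}\int_{|x-x_0|<1}\int|f|\,dv\,dx,\qquad \Delta=\|f(t_0)\|_\infty+\sup|S|_{B_1}+\|r\|_\infty.$$

*If $t_0=-\infty$, the initial term is omitted.*

*Proof.* Put $\mathsf w=e^{-\beta|v|^2}$. Let $\mathsf n=\int|f|dv$, extended evenly in $x_3$ and by zero for $t<t_0$. Let $\mathcal T$ be the solution operator of $\mathsf T+\nu$ with homogeneous initial and boundary conditions. A backward trajectory meets the wall at most once. Hence $\mathcal T$ is explicit, positive, and bounded from $L^\infty B_1$ to $L^\infty B$. By (2.1),

$$|f|\le C(\Delta+\eta\|f\|_\infty)\mathsf w+C_\eta\mathcal T(\mathsf w\mathsf n).$$

With $\eta$ small this gives $\|f\|_\infty\le C(\Delta+\sup\mathsf n)$.

Now integrate the same inequality in $v$, with a smaller $\eta$. The direct, specular and diffuse parts of $\mathcal T$ give

$$\sup\mathsf n\le C\Delta+C\sup_{t,x}\int_0^\infty e^{-cs}\int\langle v\rangle\mathsf w(v)\,\mathsf n(t-s,x-sv)\,dv\,ds .$$

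The part $s<\eta'$ is absorbed when $\eta'$ is small. For $s\ge\eta'$, the change of variable $v\mapsto x-sv$ bounds the inner integral by $C_{\eta'}\sup_{t,x_0}\int_{|x-x_0|<1}\mathsf n\,dx$. ∎

### 2.2. The slow modes

Put $\psi_i=\partial_{U_i}\log M_U$ for $i\le4$, and $\psi_5=|v-u|^2$. Explicitly,

$$\psi_{1,2}=\frac{v_{1,2}-u_{1,2}}\theta,\qquad\psi_3=\frac{|v-u|^2-5\theta}{2\theta^2},\qquad\psi_4=\frac{v_3-u_3}\theta .$$

These five functions form a basis of the collision invariants.

For the rest of this section let $u_3=0$. For $j\le3$, the function $v_3\psi_jM$ is orthogonal to $\ker\mathcal L$, by parity and because $\int v_3^2M\,dv=p$. So there is a unique $\Psi_j$, odd in $v_3$, with

$$\mathcal L\Psi_j=v_3\psi_jM,\qquad\int v_3\psi_5\Psi_j\,dv=0.$$

It is $O(e^{-\beta'|v|^2})$. By parity and this normalization,

$$\int v_3\psi_i\Psi_j\,dv=\kappa_j\delta_{ij}\quad(i\le5,\ j\le3),\qquad\kappa_j=\langle\mathcal L\Psi_j,\Psi_j\rangle>0. \tag{2.3}$$

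The transport coefficients in (1.3) are $\mathsf m=\theta\kappa_1=\theta\kappa_2$ and $\mathsf k=\theta^2\kappa_3$.

Let $\mathbb E=\ker\mathcal L\oplus\operatorname{span}(\Psi_1,\Psi_2,\Psi_3)$ and $[f,g]=\langle v_3f,g\rangle$. The even functions $\psi_1M,\psi_2M,\psi_3M,\psi_5M$ and the odd functions $\Psi_1,\Psi_2,\Psi_3,\psi_4M$ span two isotropic subspaces. The pairing between them is diagonal and positive. So $[\cdot,\cdot]$ has signature $(4,4)$ on $\mathbb E$.

Let $\Pi$ be the $[\cdot,\cdot]$-orthogonal projection onto $\mathbb E$, and put $\Pi^\perp=I-\Pi$. The adjoint $\Pi^*$ for $\langle\cdot,\cdot\rangle$ is a projection onto $v_3\mathbb E$. Since $\mathcal L\mathbb E\subset v_3\mathbb E$,

$$v_3\Pi=\Pi^*v_3,\qquad\mathcal L\Pi=\Pi^*\mathcal L .$$

The operators $\Pi$, $\Pi^*$ and $\mathcal L\Pi$ have finite rank, map $B_1$ to $B$, satisfy (2.1), and are holomorphic in $(V,p)$.

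If $\Pi g=0$, then $\mathbf Pg=-\Pi(I-\mathbf P)g$. Therefore

$$\langle\mathcal Lg,g\rangle\ge c\|g\|_\nu^2\qquad\text{when }\Pi g=0. \tag{2.4}$$

Define $\mathcal C_U=\mathcal L\Pi^\perp-v_3\Pi$.

**Lemma 2.** *Let $U(\xi)\in\mathcal U$, $\xi\ge0$, satisfy $u_3=0$, $V(0)=V_w$ and $|\partial_\xi U|\le\eta^2$, with $\eta$ small. For $S\in L^\infty B_1$ and $r\in B$, the problem*

$$v_3\partial_\xi f+\mathcal C_Uf=S,\qquad\mathcal B\Big(\Pi^\perp f+\sum_{i\le4}m_i\psi_iM\Big)\Big|_{\xi=0}=r$$

*has a unique solution $(f,m)\in L^\infty B\times\mathbb R^4$. It satisfies $\|f\|_\infty+|m|\le C\Delta$, where $\Delta=\sup|S|_{B_1}+|r|_B$.*

*Proof. Step 1: a coercive problem.* Let $U$ be constant. By (2.4), $\tilde{\mathcal L}=\mathcal L\Pi^\perp+\Pi^*\Pi$ is coercive for $\|\cdot\|_\nu$. For $0\le s\le1$ consider bounded solutions of

$$v_3\partial_\xi f+\big((1-s)\nu+s\tilde{\mathcal L}\big)f=S,\qquad\mathcal Bf=r.$$

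Assume that either $V=V_w$, or $f(0)=0$. Multiply by $e^{-\sigma|\xi-\xi_0|}f/M$ with $\sigma$ small, and use (2.2). This gives

$$\int e^{-\sigma|\xi-\xi_0|}\|f\|_\nu^2\,d\xi\le C\Delta\|f\|_\infty.$$

Lemma 1 then yields $\|f\|_\infty\le C\Delta$. For $s=0$ the problem is solved explicitly. If $V=V_w$, the method of continuity shows that it is solvable for $s=1$.

*Step 2: constant $U$.* The equation of the lemma splits into equations for $e=\Pi f$ and $g=\Pi^\perp f$:

$$v_3(\partial_\xi e-e)=\Pi^*S,\qquad v_3\partial_\xi g+\mathcal Lg=(I-\Pi^*)S.$$

The first is an ODE in $\mathbb E$. It has a unique bounded solution, of size $O(\Delta)$. Step 1 applies to the second. So $\|f\|_\infty\le C\Delta$ whenever $f(0)=0$.

Now let $V=V_w$ and write $n=\sum m_i\psi_iM$. We claim that the map

$$(g,m)\mapsto\big(v_3\partial_\xi g+\mathcal Lg,\ \mathcal B(g(0)+n)\big),\qquad\Pi g=0,$$

is a bijection onto the pairs $(S,r)$ with $\Pi^*S=0$.

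Suppose $(g,m)$ lies in its kernel. The mass flux $[g(0)+n,M]=\rho m_4$ vanishes, so $n$ is even in $v_3$. Hence $[g,g]=[g+n,g+n]\le0$ at $\xi=0$, by (2.2). The energy identity with weight $e^{-\sigma\xi}$ and (2.4) give $g=0$. Since $[n,n]=0$ and $\alpha>0$, (2.2) now forces $n$ to be a multiple of $\mu$. Thus $m=0$, and the map is injective.

Given $(S,r)$ with $\Pi^*S=0$, let $\tilde f$ solve the problem of Step 1 with $s=1$. Then $g=\Pi^\perp\tilde f$ solves $v_3\partial_\xi g+\mathcal Lg=S$. The function $\tilde e=\Pi\tilde f$ is bounded and satisfies $[\partial_\xi\tilde e,\cdot]+\langle\tilde e,\cdot\rangle=0$ on $\mathbb E$. Because the signature is $(4,4)$, $\tilde e(0)$ lies in a fixed four-dimensional space. So the image of $\{m=0\}$ has codimension at most four. By injectivity, the four parameters $m$ supply a complement.

This proves the claim. The estimate follows from the open mapping theorem, and it is uniform in $p$ by compactness.

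*Step 3: variable $U$.* Localize with cutoffs $\chi(\eta\xi-j)$, $j\ge0$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. Freeze $U$ at $\xi=j/\eta$. The errors are $O(\eta)\|f\|_\infty$ in $B_1$, and the pieces with $j\ge1$ vanish at the wall. Step 2 gives

$$\|f\|_\infty+|m|\le C\Delta+C\eta\|f\|_\infty,$$

which is the a priori estimate. Existence follows by the method of continuity along $U(0)+s(U-U(0))$. ∎

## 3. Function spaces near the wall

### 3.1. Coordinates and parameters

By (H1), the problem

$$X_t+\bar u^E(t,\bar x,X)\cdot\nabla_{\bar x}X=u_3^E(t,\bar x,X),\qquad X|_{t=0}=y$$

has an analytic solution $X(t,\bar x,y)$ near $t=y=0$. By uniqueness it vanishes at $y=0$. Put

$$x_3=X(t,\bar x,y),\qquad J=X_y,\qquad \zeta=y/h.$$

In Sections 3 and 4, $\partial_t$ and $\bar\partial=\nabla_{\bar x}$ are taken at fixed $y$. The operators $\mathsf T$, $D_t$ and $\nabla$ keep their original meaning. Then

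$$hJ\,\mathsf T=v_3\partial_\zeta+\mathcal D,\qquad\mathcal D=hJ(\partial_t+\bar v\cdot\bar\partial)-(X_t+\bar v\cdot\bar\partial X)\partial_\zeta. \tag{3.1}$$

We use three small parameters, chosen in the order $a,\delta,h$. In Sections 3 and 4, constants may depend on $a$. Unless stated otherwise, they do not depend on $\delta$, $h$, or the index $n$ below. Any positive power of $h$ is smaller than any power of $\delta$ that occurs.

For $0\le n\le N=\lfloor1/h\rfloor$ define the decreasing rhombi

$$\Sigma_n=\{\zeta:|\Im\zeta|<a_n\min(\Re\zeta,L_n-\Re\zeta)\},\qquad a_n=(2-nh)a,\quad L_n=\frac{(2-nh)\delta^3}{8h}.$$

Functions *at level $n$* are defined for real $|t|\le\delta^2/8$, $\bar x\in\mathbb T^2$ and $\zeta\in\Sigma_n$, and are holomorphic in $\zeta$.

### 3.2. Superpositions of exponentials

For $\omega=(\lambda,k)\in\mathbb C\times\mathbb Z^2$ put $\langle\omega\rangle=1+|\lambda|+|k|$, and define

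$$H(\omega)=\max(\Re\lambda+|\Im\lambda|,\ a|k|),\qquad\tau=\frac12+\frac t{\delta^2}-\frac y{\delta^3},$$

$$e_\omega=\exp\Big(\lambda\tau+ik\cdot\bar x-\Big(1-\frac{2y}{\delta^3}\Big)H(\omega)\Big).$$

We have $2H-\Re\lambda\ge\max(|\Re\lambda|,|\Im\lambda|,a|k|)$. The real parts of $\tau$ and $1-2y/\delta^3-\tau$ are at least $\frac18$, and $|\Im\tau|\le a/4$. It follows that

$$|e_\omega|\le e^{-c(|\lambda|+|k|)},\qquad\partial_te_\omega=\frac\lambda{\delta^2}e_\omega,\qquad\partial_\zeta e_\omega=\gamma e_\omega, \tag{3.2}$$

where $\gamma=h\delta^{-3}(2H-\lambda)$ satisfies $|\arg\gamma|\le\pi/4$ and $|\gamma|\simeq h\delta^{-3}(|\lambda|+|k|)$.

For a bounded holomorphic function $\phi$ on $\Sigma_n$, with values in a Banach space, put

$$\phi^*(s)=\sup_{\zeta\in\Sigma_n}e^{-|s-\Re\zeta|}|\phi(\zeta)|,\qquad|\phi|_*=\int_{\mathbb R}\phi^*(s)\,ds.$$

Then $2\sup|\phi|\le|\phi|_*\le(L_n+2)\sup|\phi|$.

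Consider representations $g=\int_Ie_{\omega(\iota)}\phi_\iota(\zeta)\,d\iota$ by Bochner integrals over arbitrary measure spaces. Taking infima over all representations, define Banach spaces by the norms

$$\|g\|_{\mathcal A^s}=\inf\int\langle\omega\rangle^s\sup|\phi_\iota|\,d\iota,\qquad\|g\|_{\mathcal W^s}=\inf\int\langle\omega\rangle^s|\phi_\iota|_*\,d\iota .$$

The spaces $\mathcal A^s_+$ and $\mathcal W^s_+$ carry the additional weight $1+h\langle\omega\rangle$. For functions on the wall we use the same notation, with $y=0$ and constant $\phi_\iota$.

These spaces have the following properties.

**(A1) Products.** The function $H$ is subadditive. So $e_\omega e_{\omega'}/e_{\omega+\omega'}$ is a holomorphic function of $\zeta$ alone, of modulus at most $1$. Hence $\mathcal A^s$ is a Banach algebra and $\mathcal A^s\mathcal W^s\subset\mathcal W^s\subset\mathcal A^s$. The same holds for the $+$ spaces, and for any bounded bilinear map between the spaces of values.

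**(A2) Elementary bounds.** Directly from the definitions, for $0\le\sigma\le1$,

$$\|hg\|_{\mathcal W^s}\le\delta^3\|g\|_{\mathcal A^s},\qquad\|(\delta^2\partial_tg,\bar\partial g)\|_{\mathcal W^s}\le C\|g\|_{\mathcal W^{s+1}},\qquad h^\sigma\|g\|_{\mathcal W^{s+\sigma}}\le\|g\|_{\mathcal W_+^s}.$$

The last bound also holds for $\mathcal A$.

**(A3) Cauchy estimate.** The $\mathcal W^s$ norm of $y\partial_\zeta g$ at level $n+1$ is at most $C\|g\|_{\mathcal W^s_+}$ at level $n$. Indeed $|y\gamma|\le Ch\langle\omega\rangle$. Also, for $\zeta\in\Sigma_{n+1}$ the disc of radius $c|y|\le1$ about $\zeta$ lies in $\Sigma_n$, so $|y\phi'(\zeta)|\le C\phi^*(\Re\zeta)$.

**(A4) Multipliers.** Let $g(\tau,\bar x,\zeta)$ be bounded and holomorphic for $|\tau|<4$, $|\Im\bar x|<2a$, $\zeta\in\Sigma_0$. Then $\|g\|_{\mathcal A^2}\le C\sup|g|$.

To see this, expand $g$ in the functions $\tau^je^{ik\cdot\bar x}$. The coefficients are $O(4^{-j}e^{-2a|k|}\sup|g|)$, and $\|e^{ik\cdot\bar x}\|_{\mathcal A^2}\le(1+|k|)^2e^{a|k|}$. The formula

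$$\tau^j=\frac{j!}{2\pi i}\oint_{|\lambda|=j+1}e^{\lambda\tau}\lambda^{-j-1}d\lambda$$

gives $\|\tau^j\|_{\mathcal A^2}\le C2^j$, since $H(\lambda,0)\le\sqrt2|\lambda|$ and $e^{\sqrt2-1}<2$.

In particular, for small $a$, each analytic function of $(t,\bar x,y)$ that occurs below differs from its value at $t=y=0$ by $O(\delta^2)$ in $\mathcal A^2$. If it vanishes at $y=0$, it is $O(\delta^3)$.

**(A5) Pointwise bounds.** By (3.2), all $(t,\bar x)$-derivatives of $g\in\mathcal W^0$ have bounded $|\cdot|_*$ norm. Use Cauchy's estimate and the mean value inequality on discs of radius $c\zeta$. For $0<\zeta\le L_n/2$ they give

$$|\partial_{t,\bar x}^i\partial_\zeta^jg|\le C_{i,j,\delta}\,\zeta^{-j}(1+\zeta)^{-1}\|g\|_{\mathcal W^0}.$$

### 3.3. Admissible frequencies

Call $\omega$ *admissible* if

$$|\lambda|\ge\tfrac14(1+a|k|),\qquad|\arg\lambda|\le5\pi/6.$$

At such frequencies the time derivative dominates the tangential derivatives, and the heat operator is invertible. The next lemma shows that no other frequencies are needed.

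**Lemma 3.** *For $0\le s\le1$, allowing only admissible frequencies in the definitions of $\mathcal A^s$ and $\mathcal W^s$ gives the same spaces, with uniformly equivalent norms.*

*Proof.* Let $\omega$ be inadmissible. Put $\varrho=\frac12(1+a|k|)$ and $z_0=2(|\lambda|+\varrho)$. Let $\Gamma$ consist of the arc $|z|=\varrho$, $|\arg z|\le3\pi/4$ and the rays $\arg z=\pm3\pi/4$, $|z|\ge\varrho$, oriented upwards.

The point $\lambda$ lies to the left of $\Gamma$ and $z_0$ to its right. On $\Gamma$, both $|z-\lambda|$ and $|z-z_0|$ are at least $c(|z|+z_0)$. For $\tau>0$ the residue theorem gives

$$e^{\lambda\tau}=\frac1{2\pi i}\int_\Gamma e^{z\tau}\Big(\frac{\lambda-z_0}{z-z_0}\Big)^2\frac{dz}{z-\lambda}.$$

This extends to complex $\zeta$ by analyticity.

Both $H(\lambda,k)$ and $H(z,k)$, for $z\in\Gamma$, lie in $[a|k|,a|k|+1]$. Thus $e_\omega$ is a superposition of the admissible $e_{(z,k)}$, with total cost at most

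$$C\int_\Gamma z_0^2(|z|+z_0)^{s-3}|dz|\le C\langle\omega\rangle^s.\qquad∎$$

## 4. An exponentially accurate solution near the wall

### 4.1. The system

Let $V^{00}(\bar x)$ and $p^{00}(\bar x)$ be the values of $V^E$ and $p^E$ at $t=y=0$. Define the frozen state

$$U^0(\bar x,\zeta)=(V^0,0,p^{00}),\qquad V^0=V^{00}+e^{-\zeta}(V_w-V^{00}).$$

For $|\Im\bar x|<2a$ and $\zeta\in\Sigma_0$, it is within $O(a)$ of the real state $U^0(\Re\bar x,\Re\zeta)$.

In this section, $M,\psi_i,\Psi_j,\kappa_j,\mathcal L,\Pi,\mathcal C$ and $\langle\cdot,\cdot\rangle$ are evaluated at $U^0$ unless another argument is shown. Put $b_j=(\kappa_j^{-1}\int\psi_j^2M\,dv)^{1/2}$ for $j\le3$. Holomorphic functions of $U^0$, and their derivatives, are multipliers by (A4).

The unknown is $Z=(\tilde V,q,f,w,\varpi,m)$. Here $\tilde V$ and $q$ have three components, $f$ is $B$-valued, and $w,\varpi$ are scalars. The function $m(t,\bar x)$ has four components. We require $(w,\varpi)=(m_4,0)$ at $\zeta=0$. Set

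$$\begin{gathered}F=M_U+hG,\qquad G=\sum_{j\le3}q_j\Psi_j+\Pi^\perp f,\\ V=V^E+e^{-\zeta}(V_w-V^E)+\tilde V,\qquad u_3=X_t+\bar u\cdot\bar\partial X+hw,\qquad p=p^E+h\varpi .\end{gathered}\tag{4.1}$$

The norm of $Z$ at level $n$ is

$$\begin{aligned}\|Z\|_n={}&\delta^{-1}\|\tilde V\|_{\mathcal W^1_+}+\|(\partial_\zeta\tilde V,q,f,hv_3\partial_\zeta f)\|_{\mathcal W^{1/2}_+}+\delta\|\partial_\zeta q\|_{\mathcal W^0_+}+\|m\|_{\mathcal A_+^{1/2}}\\&+\delta^{1/2}\Big(\|(w,\varpi)\|_{\mathcal A^0_+}+\|\partial_\zeta(w,\varpi)\|_{\mathcal W^0_+}+h\delta^{-3}\|(w,\varpi)\|_{\mathcal W^1_+}\Big).\end{aligned}$$

Here $hv_3\partial_\zeta f$ is measured in $B_1$. Traces at $\zeta=0$ are limits along the real axis, taken for $v_3\ne0$ in the case of $f$.

Let $\mathcal E=\mathsf TF-h^{-2}Q(F,F)$ and $U_w=(V_w,0,P)$. The table defines a nonlinear map $\mathcal N(Z)$, its linear principal part $\mathcal PZ$, and a norm on their values. In it $j=1,2,3$, and rows 5 and 6 are evaluated at the wall.

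| Row | $\mathcal N(Z)$ | $\mathcal PZ$ | Space | Weight |
|---|---|---|---|---|
| 1 | $(I-\Pi^*)hJ\mathcal E+\Pi^*v_3(h\partial_\zeta f-f)$ | $hv_3\partial_\zeta f+\mathcal Cf$ | $\mathcal W^{1/2}(B_1)$ | $1$ |
| 2 | $b_j\kappa_j^{-1}\langle hJ\mathcal E,\Psi_j\rangle$ | $\partial_\zeta(b_j\tilde V_j)+b_jq_j$ | $\mathcal W^{1/2}$ | $1$ |
| 3 | $\kappa_j^{-1}\int\psi_j(U)\mathcal E\,dv$ | $\partial_\zeta q_j+b_j^2\partial_t\tilde V_j$ | $\mathcal W^0$ | $\delta$ |
| 4 | $J\int\big(\frac{\psi_5(U)}{5p},\theta\psi_4(U)\big)\mathcal E\,dv$ | $\partial_\zeta(w,\varpi)$ | $\mathcal W^0$ | $\delta^{1/2}$ |
| 5 | $\tilde V_j-hm_j$ | $\tilde V_j$ | $\mathcal A^1$ | $\delta^{-1}$ |
| 6 | $\mathcal B(h^{-1}M_{U_w+h(m,0)}+G)$ | $\mathcal B(\sum_{i\le4}m_i\psi_iM+G)$ | $\mathcal A^{1/2}(B)$ | $1$ |

For $S=(S_1,\dots,S_6)$, let $\|S\|_n'$ be the weighted sum of these six norms at level $n$.

### 4.2. Solving the principal part

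**Lemma 4.** *If $a$ is small, then for every $S$ there is $Z$ with $\|Z\|_n\le C_0\|S\|'_n$ and*

$$\sup|\mathcal PZ-S|\le e^{-c/h}\|S\|_n'.$$

*If $S$ is real for real $\zeta$, then $Z$ can be chosen so too.*

*Proof.* By Lemma 3, represent $S$ with admissible frequencies. Discard those with $|\lambda|>1/h$. By (3.2), this produces the stated error. For the remaining frequencies, $\langle\omega\rangle\simeq|\lambda|$ and $1+h\langle\omega\rangle\le C$.

It therefore suffices to solve exactly for one such frequency. We factor out $e_\omega$, which replaces $\partial_t$ by $\lambda/\delta^2$ and $\partial_\zeta$ by $\partial_\zeta+\gamma$.

We treat $\bar x$, with $|\Im\bar x|<2a$, as a parameter. The solution found below is holomorphic in $\bar x$, with uniform bounds. Expanding it in Fourier series and using (A1) and (A4) converts these bounds into the required ones. The solution operator is continuous in $\omega$, so we can superpose.

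*Step 1: a scalar estimate.* Let $A(\zeta)$ be holomorphic, with $|A|\simeq A_0$ and $|\arg A|\le4\pi/9$. Integrate $(\partial_\zeta+A)\phi=g$ along the segment from $0$ to $\zeta$, whose slope is at most $2a$. For $s=\Re\zeta$ we get

$$|\phi(\zeta)|\le e^{-cA_0s}|\phi(0)|+C\int_0^se^{-cA_0(s-s')}g^*(s')\,ds'.$$

Since $g^*(s)\le e^{|s-s'|}g^*(s')$, Young's inequality gives

$$A_0|\phi|_*+\sup|\phi|\le C\big(|g|_*+(1+A_0)|\phi(0)|\big). \tag{4.2}$$

The same estimate, without the boundary term, holds for $\partial_\zeta-A$ with zero data at $L_n$.

*Step 2: rows 2, 3 and 5.* Drop the index $j$. Put $\ell=\sqrt\lambda/\delta$ and $Y_\pm=\ell b\tilde V\pm q$. The equations become

$$(\partial_\zeta+\gamma\pm\ell b)Y_\pm=\ell S_2\pm S_3,\qquad Y_+(0)+Y_-(0)=2\ell b(0)S_5 .$$

Here $|\ell|\ge1$, $|\arg\ell|\le5\pi/12$, $\arg b=O(a)$, and $|\gamma/\ell|\le Ch^{1/2}\delta^{-2}$. So (4.2) applies. Solve for $Y_-$ from $L_n$, and then for $Y_+$ from $0$. Using the equations to bound the derivatives, we obtain

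$$\begin{aligned}&\frac{|\lambda|}\delta|\tilde V|_*+|\lambda|^{1/2}\big|\big((\partial_\zeta+\gamma)\tilde V,\,q\big)\big|_*+\delta|(\partial_\zeta+\gamma)q|_*\\&\qquad\le C\Big(|\lambda|^{1/2}|S_2|_*+\delta|S_3|_*+\frac{|\lambda|}\delta|S_5|\Big).\end{aligned}$$

*Step 3: rows 1 and 6.* The boundary datum $r=S_6-\mathcal B\sum q_j(0)\Psi_j$ is now known. For $s\ge0$ put

$$\varphi(s)=\min(s,L_n-s)_+,\qquad\zeta_\sigma(s)=s+\sigma\varphi(s).$$

The parameter $\sigma$ ranges over the convex set

$$\Xi=\{|\Re\sigma|<a,\ |\Im\sigma|<a_n(1-|\Re\sigma|)\}.$$

Then $\zeta_\sigma$ maps $(0,L_n)$ into $\Sigma_n$. Extend $S_1$ by zero on $[L_n,\infty)$. On the half-line consider

$$hv_3\partial_sf_\sigma+\zeta_\sigma'\big(h\gamma v_3+\mathcal C_{U^0(\bar x,\zeta_\sigma)}\big)f_\sigma=\zeta_\sigma'\,S_1(\zeta_\sigma),$$

with the boundary condition of Lemma 2.

In the variable $\xi=s/h$, this is a perturbation of size $O(a+h|\gamma|)$ of the problem of Lemma 2 for the real state $U^0(\Re\bar x,h\xi)$. The constant in that lemma does not depend on $a$. So for small $a$ there is a unique bounded solution $(f_\sigma,m_\sigma)$, holomorphic in $(\sigma,\bar x)$.

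Conjugation by $e^{-|s-s_0|}$ is a further perturbation of size $O(h)$. For imaginary $\sigma$ this yields

$$|f_\sigma(s)|_B\le C\big(S_1^*(s)+e^{-s}|r|_B\big),\qquad|m_\sigma|\le C\big(S_1^*(0)+|r|_B\big). \tag{4.3}$$

For real $\sigma$, uniqueness gives $f_\sigma=f_0\circ\zeta_\sigma$. Hence $\sigma\mapsto f_\sigma(s)$ extends $f_0$ holomorphically to $s+\varphi(s)\Xi$. These sets are convex and symmetric about the real axis, so the extensions agree on overlaps. Imaginary $\sigma$ suffice to cover $\Sigma_n$.

We obtain a holomorphic solution $f$ on $\Sigma_n$. By (4.3) and the equation,

$$|f|_*+|hv_3(\partial_\zeta+\gamma)f|_*+|m|\le C\big(|S_1|_*+|S_6|_B+|q|_*\big).$$

*Step 4: row 4.* Apply (4.2) with $A=\gamma$ and initial value $(m_4,0)$. Here $|\gamma|\simeq h\delta^{-3}|\lambda|$ and $1+|\gamma|\le C|\lambda|^{1/2}$. So

$$h\delta^{-3}|\lambda|\,|(w,\varpi)|_*+\sup|(w,\varpi)|\le C\big(|S_4|_*+|\lambda|^{1/2}|m|\big).$$

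The derivative $(\partial_\zeta+\gamma)(w,\varpi)$ equals $S_4$.

Together these estimates bound $\|Z\|_n$. The spaces are invariant under conjugation and $\mathcal P$ is real, so we may take real parts. ∎

The parameter $a$ is now fixed.

### 4.3. The remaining terms

**Lemma 5.** *Let $\mathcal R=\mathcal N-\mathcal P$. Then $\|\mathcal R(0)\|'_1\le C_1$. For every $C_2$ there is $C_3$ such that, for small $\delta$ and then small $h$,*

$$\|\mathcal R(Z)-\mathcal R(\hat Z)\|'_{n+1}\le C_3\delta^{1/2}\|Z-\hat Z\|_n\qquad\text{whenever }\|Z\|_n,\|\hat Z\|_n\le C_2 .$$

*Proof.* We write $g=O(A)$ in a given space if both its norm and its Lipschitz constant in $Z$, on this ball, are at most $CA$. The constant $C$ may depend on $C_2$. Products are estimated by (A1).

*Basic quantities.* Put $U'=U-U^E$. The equation for $X$ gives $u_3'=\bar u'\cdot\bar\partial X+hw$. By (A4), $J-1=O(\delta^2)$ and $X_t,\bar\partial X=O(\delta^3)$ in $\mathcal A^2$. The definition of $\|Z\|_n$ and (A2) then give

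$$\begin{array}{ll}V'=O(1),\quad(u_3',p')=O(\delta^{5/2})&\text{in }\mathcal W^1_+,\\[2pt] U-U^0=O(\delta)&\text{in }\mathcal A^1,\\[2pt] \partial_\zeta V'=O(1),\quad\partial_\zeta(u_3',p'),\ h\partial_tU,\ h\bar\partial U=O(\delta)&\text{in }\mathcal W^{1/2},\\[2pt] \partial_\zeta U=(\partial_\zeta V^0+\partial_\zeta\tilde V,0,0)+O(\delta),\quad h\partial_\zeta q=O(\delta)&\text{in }\mathcal W^{1/2},\\[2pt] \partial_tU'=(\partial_t\tilde V,0,0)+O(1),\quad\bar\partial U'=O(1)&\text{in }\mathcal W^0,\\[2pt] \partial_t\tilde V,\ \partial_\zeta q=O(\delta^{-1})&\text{in }\mathcal W^0 .\end{array}\tag{4.4}$$

By Taylor expansion about $U^0$, any function of $U$ that is holomorphic near $\mathcal U$ equals its value at $U^0$ plus $O(\delta)$ in $\mathcal A^1$. This applies to $M_U\in B$ and to its differential.

Next, $G=O(1)$ in $\mathcal W^{1/2}_+(B)$. The coefficients $X_t$ and $\bar\partial X$ are $y$ times analytic functions. So (A2) and (A3) give, at level $n+1$,

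$$\mathcal DG=O(1)\ \text{in }\mathcal W^0(B_1),\qquad h\mathcal DG=O(\delta)\ \text{in }\mathcal W^{1/2}(B_1). \tag{4.5}$$

This is the only place where a level is lost.

*Rows 1 and 2.* By (3.1),

$$hJ\mathcal E=(v_3\partial_\zeta+\mathcal D)(M_U+hG)-J\big(2Q(M_U,G)+hQ(G,G)\big).$$

Use (4.4), (4.5) and $\mathcal L\Psi_j=v_3\psi_jM$. In $\mathcal W^{1/2}(B_1)$ we obtain

$$hJ\mathcal E=\sum_{j\le3}(\partial_\zeta V^0_j+\partial_\zeta\tilde V_j+q_j)\,v_3\psi_jM+(I-\Pi^*)(hv_3\partial_\zeta f+\mathcal Lf)+O(\delta).$$

The operator $I-\Pi^*$ annihilates the sum, and its range is orthogonal to $\mathbb E$. With (2.3) and $\tilde V=O(\delta)$, we get

$$\mathcal R_1=O(\delta),\qquad\mathcal R_{2,j}=b_j\partial_\zeta V_j^0+O(\delta).$$

The term $b_j\partial_\zeta V^0_j$ is bounded in $\mathcal W^{1/2}$ and does not depend on $Z$.

*Rows 3 and 4.* The moments $\int\psi_i(U)\,\mathsf TM_U\,dv$ are

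$$\theta^{-1}(\rho D_tu+\nabla p)\ \ (i=1,2,4),\qquad\theta^{-2}\big(\tfrac52\rho D_t\theta-D_tp\big)\ \ (i=3),\qquad3D_tp+5p\operatorname{div}u\ \ (i=5).$$

They vanish for $U=U^E$, and their coefficients are polynomials in $U$ and $1/\theta$. So the terms in which the derivative falls on $U^E$ sum to an expression with a factor $U'$. This expression is $O(1)$ in $\mathcal W^0$.

For the other terms, use

$$D_t=\partial_t+\bar u\cdot\bar\partial+J^{-1}w\partial_\zeta,\qquad J\operatorname{div}u'=\bar\partial\cdot(J\bar u')+\partial_\zeta w,$$

$$\nabla p'=\big(h\bar\partial\varpi-J^{-1}\bar\partial X\,\partial_\zeta\varpi,\ J^{-1}\partial_\zeta\varpi\big).$$

Since $w=O(\delta^{-1/2})$ in $\mathcal A^0$, (4.4) gives in $\mathcal W^0$

$$D_tV'=\partial_t\tilde V+O(\delta^{-1/2}),\qquad D_t(u_3',p')=O(1),$$

$$J\operatorname{div}u'=\partial_\zeta w+O(1),\qquad J\nabla p'=(0,0,\partial_\zeta\varpi)+O(1).$$

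The coefficient of $D_tV_j$ in the $j$-th moment is $\int\psi_j(U)^2M_U\,dv=\kappa_jb_j^2+O(\delta)$.

It remains to treat $G$. For every collision invariant $\psi$, the flux $\int v_3\psi\,\Pi^\perp f\,dv$ vanishes identically. So by (4.5), for $i\le5$,

$$\int\psi_i(U)\,h\mathsf TG\,dv=J^{-1}\sum_j\int v_3\psi_i(U)\,\partial_\zeta(q_j\Psi_j)\,dv+O(1)=\sum_j\kappa_j\delta_{ij}\,\partial_\zeta q_j+O(1).$$

The last step uses (2.3) and $(U-U^0)\partial_\zeta q=O(1)$. We conclude that $\mathcal R_3=O(\delta^{-1/2})$ and $\mathcal R_4=O(1)$ in $\mathcal W^0$.

*Rows 5 and 6.* By (A2), $\mathcal R_5=O(h^{1/2})$ in $\mathcal A^1$. We have $\mathcal BM_{U_w}=0$ and $P-p^{00}=O(\delta^2)$. So Taylor expansion gives $\mathcal R_6=O(\delta)$ in $\mathcal A^{1/2}(B)$.

After multiplication by the weights in the table, every term other than $b_j\partial_\zeta V^0_j$ is $O(\delta^{1/2})$. Both assertions follow. ∎

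### 4.4. The iteration

Take $C_2=2C_0C_1$. Fix $\delta$ so small that Lemma 5 applies and $C_0C_3\delta^{1/2}\le\frac12$. From now on, constants may depend on $\delta$.

**Proposition 6.** *For small $h$ there is a real $F$ of the form (4.1), defined for $|t|\le\delta^2/8$ and $0\le y\le\delta^3/16$, such that*

$$|\mathcal E|_{B_1}+|\mathcal BF|_B\le e^{-c/h}, \tag{4.6}$$

$$\big|\partial_{t,\bar x}^i\partial_\zeta^j(U',\partial_\zeta U',G)\big|\le C_{ij}\,\zeta^{-j}(1+\zeta)^{-1},\qquad U'=U-U^E. \tag{4.7}$$

*Moreover, $w$ and $\varpi$ are bounded, and $U-U_w=O(h)$ at the wall.*

*Proof.* Start from $Z^{(1)}=0$ and $S^{(1)}=\mathcal R(0)$. Let $\dot Z^{(n)}$ be given by Lemma 4 for the source $S^{(n)}$ at level $n$. Put

$$Z^{(n+1)}=Z^{(n)}-\dot Z^{(n)},\qquad S^{(n+1)}=\mathcal R(Z^{(n+1)})-\mathcal R(Z^{(n)}).$$

The norms decrease with the level. So by induction, $\|S^{(n)}\|'_n\le2^{1-n}C_1$ and $\|Z^{(n+1)}\|_n\le C_2$. Telescoping gives

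$$\mathcal N(Z^{(N)})=S^{(N)}+\sum_{n<N}\big(S^{(n)}-\mathcal P\dot Z^{(n)}\big).$$

The right side is uniformly $O(e^{-c/h})$. Take $Z=Z^{(N)}$.

Applying $I-\Pi^*$ to row 1 bounds $(I-\Pi^*)\mathcal E$. Rows 2, 3 and 4 bound $\langle\mathcal E,e\rangle$ for all $e\in\mathbb E$, hence $\Pi^*\mathcal E$.

Row 5 and the wall condition on $(w,\varpi)$ give $U=U_w+h(m,0)+O(e^{-c/h})$ at the wall. Row 6 then bounds $\mathcal BF$. This proves (4.6), after decreasing $c$. The bound (4.7) is (A5). ∎

## 5. Extension to the interior

We return to the variables $(t,x)$, and write $\mathcal E(F)=\mathsf TF-\varepsilon^{-1}Q(F,F)$. Choose $d>0$ so that the region of Proposition 6 contains $\{x_3\le8d\}$.

**Proposition 7.** *There is $T_1>0$ such that, for small $\varepsilon$, there is a function $F^a=M_{U^a}+hG^a$ on $[-T_1,T_1]\times\Omega$ with the following properties.*

1. *It equals the function of Proposition 6 for $x_3\le4d$.*
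2. *$U^a\in\mathcal U$, $U^a=U_w$ at the wall, and $\|G^a\|_\infty\le C$.*
3. *$|U^a-U^E|\le Ch\big(1+(x_3+h)^{-1}\big)$ and $|\nabla_{t,x}U^a|\le C(1+h^{-1}\mathbf 1_{x_3<d})$.*
4. *$|\mathcal E(F^a)|_{B_1}\le e^{-c/h}+C\varepsilon^{13}\mathbf 1_{x_3\ge4d}$ and $|\mathcal BF^a|_B\le e^{-c/h}$.*

*Proof.* Let $\chi(x_3)$ equal $1$ on $[0,6d]$ and vanish beyond $7d$. Multiply $U'$ and $G$ by $\chi$. By (4.7), on $\{x_3\ge d\}$ the resulting function $F_0$ has the form

$$M_U+\varepsilon\hat G,\qquad U-U^E=O(h),\quad\hat G=O(1). \tag{5.1}$$

In this proof, $O$-bounds on $\{x_3\ge d\}$ include all $(t,x)$-derivatives. For functions of the form (5.1),

$$\mathcal E=\mathsf T(M_U+\varepsilon\hat G)-2Q(M_U,\hat G)-\varepsilon Q(\hat G,\hat G). \tag{5.2}$$

This is $O(1)$ in $B_1$, and its five conserved moments are $O(h)$.

Let $\mathcal E_0=\chi_1\mathcal E(F_0)$, where $\chi_1$ vanishes on $[0,5d]$ and equals $1$ beyond $6d$. By (4.6), $\mathcal E(F_0)-\mathcal E_0$ is exponentially small.

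Suppose that $F_j$ has the form (5.1), and that $\mathcal E_j=O(h^j)$ has conserved moments $O(h^{\max(j,1)})$. Let $\dot M=dM_{U^E}\dot U$, where $\dot U$ solves

$$\int(1,v,|v|^2)\,(\mathsf T\dot M+\mathcal E_j)\,dv=0,\qquad\dot U|_{t=0}=0 .$$

This is the linearized Euler system at $U^E$. It is symmetrizable hyperbolic, with a propagation speed $C_*$ that does not depend on $j$.

If $\mathcal E_j$ is supported in $\{x_3\ge5d-C_*|t|\}$, then so is $\dot U$. We take $T_1\le\min(d/C_*,\delta^2/8)$, so the wall plays no role. Local energy estimates give $\dot U=O(h^{\max(j,1)})$.

Next solve

$$\mathcal L_{U^E}\dot G=-\mathcal E_j-\mathsf T\dot M+2Q(\dot M,\hat G),\qquad\mathbf P\dot G=0.$$

The right side has zero conserved moments, so $\dot G=O(h^j)$ in $B$. Put

$$F_{j+1}=M_{U+\dot U}+\varepsilon(\hat G+\dot G),\qquad\mathcal E_{j+1}=\mathcal E_j+\mathcal E(F_{j+1})-\mathcal E(F_j).$$

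We have $M_{U+\dot U}-M_U=\dot M+O(h^{j+1})$. Formula (5.2) then gives $\mathcal E_{j+1}=O(h^{j+1})$, with the same support property.

Take $F^a=F_{26}$, and let $U$ be its state. Define $U^a=U-\chi(x_3)(U-U_w)|_{x_3=0}$. This changes the Maxwellian by $O(h)$, and we include the difference in $hG^a$. The listed properties follow from Proposition 6. ∎

## 6. Proof of the theorem

### 6.1. Stability

Put

$$\Phi=c_1(2d-x_3-\Lambda t)_+,\qquad T=\min(T_1,d/\Lambda),$$

where $\Lambda$ is chosen below. For $|t|\le T$, the function $\Phi$ is positive on $\{x_3<d\}$, vanishes on $\{x_3\ge3d\}$, and is at most $3dc_1$. Fix $c_1$ so small that

$$e^{\Phi/h}\big(|\mathcal E(F^a)|_{B_1}+|\mathcal BF^a|_B\big)\le C\varepsilon^{13}.$$

In this subsection $M$, $\mathcal L$, $\mathbf P$ and $\|\cdot\|$ refer to $U^a$. The function $F=F^a+e^{-\Phi/h}R$ solves (1.1) if and only if

$$\mathsf TR+\frac1\varepsilon\mathcal LR+\frac{c_1}h(\Lambda+v_3)\mathbf 1_{\Phi>0}R-\frac2hQ(G^a,R)=S,\qquad\mathcal BR=r, \tag{6.1}$$

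where

$$S=\varepsilon^{-1}e^{-\Phi/h}Q(R,R)-e^{\Phi/h}\mathcal E(F^a),\qquad r=-e^{\Phi/h}\mathcal BF^a.$$

First regard $S$ and $r$ as given on $[t_0,T]$, where $t_0\in\{-T,0\}$. Then (6.1) has a unique bounded solution for each bounded initial datum. This follows from a Neumann series with an exponential weight in time. Indeed $K$ is bounded on $B$, and the terms with $1/h$ are $O(h)$ relative to $\nu/\varepsilon$.

With $\Delta$ as in Lemma 1, we claim that

$$\|R\|_\infty\le C\varepsilon^{-3}\Delta. \tag{6.2}$$

Multiply (6.1) by $\chi R/M$, where now $\chi=e^{-|x_3-s|}$ with $s\ge0$. Put $R^\perp=(I-\mathbf P)R$. At the wall $M$ is a multiple of $\mu$, so (2.2) applies. Using Proposition 7, we get

$$\begin{aligned}&\frac12\frac d{dt}\int\chi\|R\|^2+\frac c\varepsilon\int\chi\|R^\perp\|_\nu^2+\frac{c_1\Lambda}h\int_{\Phi>0}\chi\|R\|^2\\&\quad\le C\int\chi\Big(1+\frac{\mathbf 1_{\Phi>0}}h\Big)\|\langle v\rangle^{3/2}R\|^2+\frac Ch\int\chi\|R\|_\nu\|R^\perp\|_\nu+C\Delta\|R\|_\infty .\end{aligned}$$

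The constant $C$ does not depend on $\Lambda$. Splitting the velocity integral at $|v|=h^{-1/4}$ gives

$$\|\langle v\rangle^{3/2}R\|^2\le C\|R\|^2+Ch^{-1/2}\|R^\perp\|^2_\nu+Ce^{-c/\sqrt h}|R|_B^2 .$$

Also $\|R\|_\nu\le C\|R\|+\|R^\perp\|_\nu$.

Fix $\Lambda$ so large that the term $h^{-1}\int_{\Phi>0}\chi\|R\|^2$ is absorbed on the left. For small $h$, Young's inequality and the dissipation absorb the terms in $R^\perp$. Gronwall's lemma gives

$$\sup_{t,s}\int\chi\|R\|^2\le C\big(\Delta\|R\|_\infty+\varepsilon^4\|R\|_\infty^2\big).$$

Now apply Lemma 1 in the variables $(t,x)/\varepsilon$, treating the terms with $1/h$ as sources. With the Cauchy–Schwarz inequality we obtain

$$\|R\|_\infty\le C\Delta+Ch\|R\|_\infty+C\varepsilon^{-3/2}\big(\Delta\|R\|_\infty+\varepsilon^4\|R\|^2_\infty\big)^{1/2}.$$

This implies (6.2).

Suppose $\|R(t_0)\|_\infty\le2\varepsilon^9$. By (6.2), the nonlinear problem is then a contraction on the ball $\|R\|_\infty\le\varepsilon^5$. Its solution satisfies

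$$\|R\|_\infty\le C\varepsilon^{-3}\big(\|R(t_0)\|_\infty+\varepsilon^{13}\big). \tag{6.3}$$

### 6.2. Positivity, and parts (i) and (iii)

Let $F=F_+-F_-$ be one of these solutions. Then $F=M+O(h)$ in $B$. Hence its collision frequency is at least $c\langle v\rangle$, and $j(F)>0$ at the wall. Moreover $F_-$ vanishes for $|v|\le\varrho_h$, where $\varrho_h\to\infty$ as $h\to0$.

On $\{|v|\ge\varrho_h\}$,

$$-Q^+(F,F)\le2Q^+(F_+,F_-)\le C(\varrho_h^{-1}+h)\langle v\rangle e^{-\beta|v|^2}|F_-|_B .$$

At the wall, $F_-(v)\le F_-(\bar v,-v_3)$ for $v_3>0$.

Integrate along specularly reflected trajectories, which preserve $|v|$. Since $\varrho_h^{-1}+h\to0$, the gain term is absorbed in the norm $\sup_te^{c(t-t_0)/2\varepsilon}\|F_-(t)\|_\infty$. We obtain

$$\|F_-(t)\|_\infty\le2e^{-c(t-t_0)/2\varepsilon}\|F_-(t_0)\|_\infty. \tag{6.4}$$

First solve from $t_0=-T$ with $R(-T)=0$. By (6.3), this solution has $\|R\|_\infty\le C\varepsilon^{10}$. By (6.4), its negative part at $t=0$ is $O(e^{-cT/2\varepsilon})$. This is negligible even after multiplication by $e^{\Phi/h}$.

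Define $F_\varepsilon(0)$ to be the positive part of this solution at $t=0$. The corresponding remainder is still $O(\varepsilon^{10})$. Solving from $t_0=0$ gives $F_\varepsilon$, which is nonnegative by (6.4) and satisfies $\|F_\varepsilon-F^a\|_\infty\le C\varepsilon^7$. Part (i) follows from Proposition 7.

The data in (iii) have $\|R(0)\|_\infty\le2\varepsilon^9$. So (6.3) and (6.4) prove (iii).

### 6.3. The Prandtl limit

Put $z=x_3/h$, and let $V_\varepsilon(t,\bar x,z)$ be the function $V$ of (4.1). By (4.7), the $V_\varepsilon$ are uniformly Lipschitz for bounded $z$, and bounded in $C^\infty$ on compact subsets of $\{z>0\}$. Along a subsequence they converge locally uniformly to some $V^P$. It satisfies

$$V^P|_{z=0}=V_w,\qquad|V^P-V^\infty|\le C/(1+z).$$

By (4.1), $u_3$ and $p-P$ are $O(h(1+z))$. Hence

$$F_\varepsilon=M_\varepsilon+hG_\varepsilon,\qquad M_\varepsilon=M_{(V_\varepsilon,0,P)},$$

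with $G_\varepsilon$ bounded in $B$ for bounded $z$. This proves the convergence in (ii) for bounded $z$. For large $z$ it follows from (i).

Pass to a further subsequence along which $G_\varepsilon$ converges weakly-$*$ to some $G$. Put $M=M_{(V^P,0,P)}$. Equation (1.1) reads

$$h(\partial_t+\bar v\cdot\nabla_{\bar x})F_\varepsilon+v_3\partial_zF_\varepsilon=2Q(M_\varepsilon,G_\varepsilon)+hQ(G_\varepsilon,G_\varepsilon).$$

In the limit, $\mathcal LG=-v_3\partial_zM$. Pairing with $\Psi_j$ and using (2.3) gives

$$\int v_3\psi_jG\,dv=-\kappa_j\partial_zV^P_j\qquad(j\le3).$$

Define $W$ by $\rho W=\int v_3G\,dv$. Then

$$\int v_3\bar v\,G\,dv=\rho W\bar u-\mathsf m\,\partial_z\bar u,$$

$$\int v_3\frac{|v|^2}2G\,dv=\rho W\Big(\frac52\theta+\frac{|\bar u|^2}2\Big)-\mathsf m\,\bar u\cdot\partial_z\bar u-\mathsf k\,\partial_z\theta .$$

For $\psi=1,\bar v,|v|^2/2$ we have $\int v_3\psi M_\varepsilon\,dv=0$. So the conservation laws of $F_\varepsilon$ converge to

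$$\partial_t\int\psi M\,dv+\nabla_{\bar x}\cdot\int\bar v\psi M\,dv+\partial_z\int v_3\psi G\,dv=0 .$$

These are the equations (1.3) in conservative form.

Finally, $F_\varepsilon$ has no mass flux through the wall. So the mass equation holds against test functions that do not vanish at $z=0$, and this gives $W|_{z=0}=0$. The theorem is proved. ∎
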